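\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title[Aharonov--Bohm operators with Poisson poles]{Localization and delocalization for Aharonov--Bohm operators with Poisson distributed poles}
\author{Claude}
\date{Autonomous unpublished manuscript}

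\begin{abstract}
We consider the planar Schr\"odinger operator whose magnetic field consists of Aharonov--Bohm solenoids placed at the points of a Poisson process, with independent, identically distributed circulations. Unless all the circulations are integers, we prove Anderson localization and strong dynamical localization at the bottom of the spectrum. For a small fixed circulation, we prove localization between the first Landau levels of the mean field and dynamical delocalization near each of them. The main tool is a Wegner estimate, valid at all energies, obtained by moving all the poles along rays together with the boundary of the box.
\end{abstract}

\maketitle

\section{Introduction}

We study a quantum particle moving in the plane among infinitely many thin solenoids placed at random. A solenoid at $a\in\R^2$ with circulation $\alpha$ is described by the Aharonov--Bohm potential
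\[
A_a^\alpha(x)=\alpha\,\frac{(-(x_2-a_2),\,x_1-a_1)}{|x-a|^2},
\]
whose curl is $2\pi\alpha\delta_a$. We take the poles $a$ to be the points of a Poisson process of intensity $\rho$, and consider the operator $H=(i\nabla+A)^2$, where $A$ has one such singularity at each pole. There is no electric potential, and a classical particle would move freely.

This is the model of random magnetic impurities of Desbois, Furtlehner and Ouvry \cite{DFO}. They argued that, for small $\alpha$, its density of states is concentrated near shifted Landau levels of the mean field $2\pi\alpha\rho$. Its Hall conductivity was studied perturbatively in \cite{DOT}. On the rigorous side, Mine and Nomura \cite{MN} proved that the spectrum is almost surely $[0,\infty)$ and that the integrated density of states has a Lifshitz tail; see \cite{BP} for smooth vortices. A Lifshitz tail is one of the two usual inputs in a proof of Anderson localization. The other is a Wegner estimate, which bounds the probability that a finite box has an eigenvalue close to a given energy. To our knowledge, no such estimate has been available for this model, and localization has remained open at every energy.

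Localization is known for some other random magnetic fields: for a lattice model \cite{KNNN}, for certain random vector potentials \cite{Ueki}, and for bounded fields which have a positive lower bound and fluctuate on arbitrarily small scales \cite{EH}. None of these classes contains a field supported on points. For Poisson \emph{electric} potentials, localization was proved in \cite{GHK} by an argument based on monotonicity, since adding an impurity moves all the eigenvalues in the same direction. This property fails for solenoids. Indeed, Abatangelo, Felli, Noris and Nys \cite{AFNN} proved that a pole of circulation $1/2$ entering a domain lowers a simple eigenvalue if it follows a nodal line of the eigenfunction, and raises it if it follows a bisector of two nodal lines.

As in \cite{AFNN}, we regard the eigenvalues as functions of the positions of the poles. An Aharonov--Bohm potential has no length scale, so that the motion of a pole along a ray can be traded exactly for a dilation of the domain. In \cite{AFNN} this produces the blow-up at a boundary point and, in differential form, the Pohozaev-type identity in the monotonicity formula. We apply this exchange to all the poles at once, and move the boundary with them. Then every eigenvalue is multiplied by the same factor, whatever the nodal set of its eigenfunction, while the law of the poles changes only through the intensity. This gives a Wegner estimate on average over the size of the box, which turns out to be enough.

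We deduce localization at the bottom of the spectrum for every nontrivial law of the circulations, including the constant value $1/2$ (Theorem \ref{t:bottom}). For small circulations we also prove localization between Landau levels, and we show that localization breaks down near each level (Theorem \ref{t:small}). Thus the model has a transport transition caused by magnetic disorder alone. For a constant magnetic field perturbed by a random electric potential, such a transition was established by Germinet, Klein and Schenker \cite{GKS}.

\section{Statement of the main results}

Let $\rho>0$ and let $\nu$ be a probability measure on $[0,1)$; integer parts of the circulations can be removed by a change of gauge. Let $\omega$ be a Poisson process on $\R^2\times[0,1)$ with intensity $\rho\,dx\otimes\nu$. We regard $\omega$ as a locally finite set of poles $a$ carrying circulations $\alpha_a$. Identifying $\R^2$ with $\mathbb C$, we put
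\[
G(z,a)=\begin{cases}\log|z-a|,&|a|\le1,\\
\log\big|1-\frac za\big|+\operatorname{Re}\big(\frac za+\frac{z^2}{2a^2}\big),&|a|>1,\end{cases}
\]
and
\[
h_\omega(z)=\sum_{a\in\omega}\alpha_aG(z,a),\qquad A=(-\partial_2h_\omega,\partial_1h_\omega).
\]
Since $G(z,a)=O(|a|^{-3})$ locally uniformly in $z$, the series converges almost surely, and $\operatorname{curl}A=\Delta h_\omega=2\pi\sum_a\alpha_a\delta_a$.

For an open set $\Omega$, let $\cH(\Omega)$ be the domain of the closure of the form
\[
q(u)=\int|(i\nabla+A)u|^2\,dx,\qquad u\in C_c^\infty(\Omega\setminus\omega),
\]
and let $H_\Omega$ be the associated self-adjoint operator in $L^2(\Omega)$. We write $H=H_{\R^2}$ and $P_J=1_J(H)$. Almost surely there are arbitrarily large squares without poles, so that $\sigma(H)=[0,\infty)$. We denote by $\chi_x$ the indicator function of the unit square centered at $x\in\Z^2$, and we set
\[
\cQ_J(x,y)=\sup\big\{\|\chi_xf(H)\chi_y\|:\ f\text{ Borel},\ |f|\le1_J\big\}.
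\]

\begin{definition}\label{d:loc}
We say that $H$ is localized in a bounded open set $J\subset\R$ if there exist $\mu,C>0$ with the following properties.
\begin{enumerate}[\rm(a)]
\item Almost surely, the spectrum of $H$ in $J$ is pure point, and every eigenfunction $\psi$ with eigenvalue in $J$ satisfies $\|\chi_y\psi\|\le C_\psi e^{-\mu|y|}$ for all $y\in\Z^2$.
\item $\E\,\cQ_J(x,y)\le C\exp(-|x-y|^{1/60})$ for all $x,y\in\Z^2$.
\end{enumerate}
\end{definition}

We have not tried to optimize the exponent in (b).

\begin{theorem}\label{t:bottom}
Let $\rho>0$ and $\nu\ne\delta_0$. Then there exists $E_0>0$ such that $H$ is localized in $(-1,E_0)$.
\end{theorem}

To describe transport, for $g\in C_c^\infty(\R)$ we consider the moment
\[
M_g(t)=\E\,\big\|\jp{X}^5e^{-itH}g(H)\chi_0\big\|_2^2 ,
\]
where $X$ is the position operator and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. If $H$ is localized in a set containing the support of $g$, then $M_g$ is bounded. This follows from (b), from the inequality $\|T\|_2^2\le\|T\|\|T\|_1$, and from \eqref{eq:trace2}. In the next statement we use a dilation to make the mean magnetic field equal to $1$.

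\begin{theorem}\label{t:small}
Let $n_0\ge1$ be an integer and let $0<\delta<1/2$. There exists $\alpha_0>0$ such that, if $0<\alpha<\alpha_0$, $\nu=\delta_\alpha$ and $\rho=1/(2\pi\alpha)$, then:
\begin{enumerate}[\rm(i)]
\item $H$ is localized in
\[
J_\delta=\big\{E\in(-1,2n_0+2):\ \dist(E,\{2,4,6,\dots\})>\delta\big\};
\]
\item for every $n=1,\dots,n_0$ there exists $E_n\in[2n-\delta,2n+\delta]$ such that $\sup_tM_g(t)=+\infty$ for all $g\in C_c^\infty(\R)$ equal to $1$ near $E_n$.
\end{enumerate}
\end{theorem}

Part (ii) concerns the dynamics; it makes no claim about the spectral type near $E_n$. Both theorems rest on the following result, in which $\Lambda_r=(-r,r)^2$ and
\[
N(E)=\E\Tr\big(\chi_0P_{(-\infty,E]}\chi_0\big)
\]
is the integrated density of states.

\begin{theorem}\label{t:wegner}
There is an absolute constant $C$ such that, for all $\rho$ and $\nu$, all bounded intervals $J$, and all $0<s\le L$,
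\begin{equation}\label{eq:wegner}
\int_L^{L+s}\E\Tr1_J(H_{\Lambda_r})\,dr\le C\,|J|\,L^3(1+s\sqrt\rho).
\end{equation}
Moreover, $N$ is locally H\"older continuous on $\R$ with exponent $1/4$.
\end{theorem}

The average over $r$ cannot be dropped. With positive probability a given square contains no pole, and so the laws of its eigenvalues have atoms.

\subsection{Organization of the paper and main ideas}
In \S\ref{s:local} we collect invariance properties and estimates for local solutions, and in \S\ref{s:wegner} we prove Theorem \ref{t:wegner}. Rescaling all the random parameters simultaneously is a device that goes back to Klopp \cite{Klopp} for coupling constants; here it acts on the positions and on the box.

The usual formulations of multiscale analysis \cite{FS,vDK,GK} require a Wegner estimate on prescribed boxes. In \S\ref{s:msa} we therefore give a complete proof of a version suited to \eqref{eq:wegner}. Regularity of a box is defined through local solutions, so it does not refer to any boundary condition, and we may choose the auxiliary boxes by averaging. The two-box scheme is that of \cite{vDK}, the use of concentric boxes is in the spirit of \cite{Chu}, and the passage to dynamical bounds follows \cite{GK}. Theorem \ref{t:bottom} is proved in \S\ref{s:bottom}, where the initial estimate comes from the Hardy inequality of \cite{LW}, as in \cite{MN}.

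In \S\ref{s:landau} we show that many poles of small circulation act as a constant field plus a constant potential. The proof uses the factor $\prod_a|z-a|^\alpha$, which also appears in the formal computations of \cite{DFO}. In \S\ref{s:deloc} we obtain delocalization from a nonzero Fredholm index, following the strategy of \cite{BES,AG,GKS}. The appendix recalls the inequalities that we use.

\subsection{Notation}
\begin{itemize}
\item $\Lambda_r(x)=x+(-r,r)^2$. On $\Z^2$, $|x|$ denotes the supremum norm. We write $\jp x=1+|x|$.
\item $\|\psi\|_S$ is the norm in $L^2(S)$, and $\|T\|_p$ is the Schatten norm of order $p$.
\item $\cN(E,\Omega)$ is the number of eigenvalues of $H_\Omega$ not exceeding $E$.
\end{itemize}

\section{Gauge invariance, dilations and local solutions}\label{s:local}

If $h_\omega$ is changed by a harmonic function on a simply connected set $\Omega$, then $A$ changes by a gradient $\nabla\theta$, and $H_\Omega$ is conjugated by $e^{i\theta}$. This has three consequences.

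First, for a square $\Lambda$, the operator $H_\Lambda$ depends only on the poles in $\Lambda$, up to a change of gauge. Second, translating $\omega$ translates $H$, up to a change of gauge. Third, if $t\omega$ denotes the configuration with poles $ta$ and the same circulations, then $h_{t\omega}(tz)-h_\omega(z)$ is harmonic. Hence the eigenvalues satisfy
\begin{equation}\label{eq:dil}
\lambda_j(t\omega,\Lambda_{tr})=t^{-2}\lambda_j(\omega,\Lambda_r),\qquad t>0,\ j\ge1 .
\end{equation}

The eigenvalues are jointly measurable in $(\omega,r)$, and the resolvent of $H$ is measurable in $\omega$. Indeed, both are given by variational principles which can be restricted to a fixed countable family of test functions, discarding those whose support meets a pole or leaves the domain.

\begin{definition}
A local solution at energy $E$ in a square $\Lambda$ is a function $\psi\in L^2(\Lambda)$ such that $\varphi\psi\in\cH(\Lambda)$ for all $\varphi\in C_c^\infty(\Lambda)$, and $(i\nabla+A)^2\psi=E\psi$ in $\Lambda\setminus\omega$.

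For $x\in\Z^2$, the square $\Lambda_L(x)$ is $(E,m)$-regular if
\[
\|\chi_x\psi\|\le e^{-mL}\|\psi\|_{\Lambda_L(x)}
\]
for every local solution $\psi$ at energy $E$ in $\Lambda_L(x)$. Otherwise it is $(E,m)$-singular.
\end{definition}

Regularity depends only on the poles in the square. Eigenfunctions of $H_\Omega$ restrict to local solutions in every square contained in $\Omega$. If $\psi$ is a local solution in $\Lambda$ and $\varphi\in C_c^\infty(\Lambda)$ is real, then $\varphi\psi$ lies in the domain of $H_\Lambda$, and
\begin{align}
(H_\Lambda-E)(\varphi\psi)&=2i\nabla\varphi\cdot(i\nabla+A)\psi-(\Delta\varphi)\psi,\label{eq:comm}\\
q(\varphi\psi)&=E\|\varphi\psi\|^2+\big\||\nabla\varphi|\psi\big\|^2.\label{eq:cacc}
\end{align}

\begin{lemma}\label{l:apriori}
For every $\bar E\ge1$ there exists $K\ge1$ such that the following holds for $|E|\le\bar E$ and $0<\eta\le1$.
\begin{enumerate}[\rm(i)]
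\item If $r\ge3$ and $\dist(E,\sigma(H_{\Lambda_r(x)}))\ge\eta$, then every local solution at energy $E$ in $\Lambda_r(x)$ satisfies
\begin{equation}\label{eq:apriori}
\|\psi\|_{\Lambda_{r-2}(x)}\le K\eta^{-1}\|\psi\|_{\Lambda_r(x)\setminus\Lambda_{r-2}(x)}.
\end{equation}
\item If $L\ge6$ and the assumption of {\rm(i)} holds for all $r\in[3,L]$, then $\Lambda_L(x)$ is $(E,\eta^2/(16K^2))$-regular.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply \eqref{eq:comm} with a cut-off $\varphi$ equal to $1$ on $\Lambda_{r-4/3}(x)$ and vanishing outside $\Lambda_{r-2/3}(x)$. To bound the right hand side, apply \eqref{eq:cacc} with a second cut-off, equal to $1$ on the support of $\nabla\varphi$ and supported in $\Lambda_r(x)\setminus\overline{\Lambda_{r-2}(x)}$.

(ii) Inequality \eqref{eq:apriori} can be rewritten as
\[
\|\psi\|^2_{\Lambda_{r-2}(x)}\le(1+\eta^2/K^2)^{-1}\|\psi\|^2_{\Lambda_r(x)}.
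\]
We use it for $r=L,L-2,\dots$ as long as $r\ge3$, which is at least $L/4$ times. The claim follows because $\log(1+s)\ge s/2$ on $[0,1]$.
\end{proof}

\begin{lemma}\label{l:iter}
Let $\ell\ge2$, $L\ge4\ell$ and $e^{m\ell/2}\ge2\ell+3$. If all the squares $\Lambda_\ell(z)\subset\Lambda_L(x)$ with $z\in\Z^2$ are $(E,m)$-regular, then $\Lambda_L(x)$ is $(E,m/4)$-regular.
\end{lemma}

\begin{proof}
Extend a local solution $\psi$ in $\Lambda_L(x)$ by zero. For $|z-x|\le L-\ell$ we have
\[
\|\chi_z\psi\|\le e^{-m\ell}(2\ell+3)\max_{|z'-z|\le\ell+1}\|\chi_{z'}\psi\|
\le e^{-m\ell/2}\max_{|z'-z|\le\ell+1}\|\chi_{z'}\psi\|.
\]
Starting from $x$, we can use this at least $(L-\ell)/(\ell+1)\ge L/(2\ell)$ times.
\end{proof}

\section{Moving the poles: proof of Theorem \ref{t:wegner}}\label{s:wegner}

We first record how expectations depend on the intensity.

\begin{lemma}\label{l:intensity}
Let $F$ depend only on the poles in a set of area $S$, and let $|F|\le M$. Then
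\[
|\E_\rho F-\E_{\rho'}F|\le2M\sqrt S\,\big|\sqrt\rho-\sqrt{\rho'}\big|.
\]
\end{lemma}

\begin{proof}
Let $\mathsf n$ be the number of poles in the set. The conditional expectation of $F$ given $\mathsf n$ does not depend on $\rho$. Differentiating the Poisson weights, we find
\[
\frac{d}{d\rho}\E_\rho F=\frac1\rho\,\E_\rho\big[F(\mathsf n-\rho S)\big].
\]
The modulus of this quantity is at most $M\sqrt{S/\rho}$, and we integrate in $\rho$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:wegner}]
Put $n(E,r,\rho)=\E_\rho\,\cN(E,\Lambda_r)$. By \eqref{eq:trace}, for every configuration and every $E>0$,
\begin{equation}\label{eq:count}
\cN(E,\Lambda_r)\le4Er^2 .
\end{equation}
Let $1<t\le2$. The configuration $t\omega$ is a Poisson process with intensity $\rho/t^2$ and the same $\nu$. Hence \eqref{eq:dil}, Lemma \ref{l:intensity} and \eqref{eq:count} give
\[
n(t^2E,r,\rho)=n(E,tr,\rho/t^2)\le n(E,tr,\rho)+C(t-1)E\sqrt\rho\,r^3 .
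\]
We now absorb the dilation of the square by integrating in $r$. Using \eqref{eq:count} again,
\[
\int_L^{L+s}n(E,tr,\rho)\,dr\le\int_L^{t(L+s)}n(E,r,\rho)\,dr
\le\int_L^{L+s}n(E,r,\rho)\,dr+C(t-1)EL^3 .
\]
It follows that
\[
\int_L^{L+s}\big(n(t^2E,r,\rho)-n(E,r,\rho)\big)\,dr\le C(t-1)E\,L^3(1+s\sqrt\rho).
\]
Since $(t-1)E\le t^2E-E$, this is \eqref{eq:wegner} for $J=(E,t^2E]$. The operator $H_{\Lambda_r}$ has no spectrum in $(-\infty,0]$, so the general case follows by covering $J\cap(0,\infty)$ with intervals of this form.
\end{proof}

\begin{proof}[Proof of the H\"older continuity of $N$]
Let $\bar n_r(E)=n(E,r,\rho)/(4r^2)$. We first check that $\bar n_r(E)\to N(E)$ as $r\to\infty$ at the continuity points of $N$. Take $\varphi\in C_c^\infty(\Lambda_r)$ with $0\le\varphi\le1$, $\varphi=1$ on $\Lambda_{r-1}$ and $|\nabla\varphi|\le C$. Then
\[
\Tr\big(\varphi(E-H)_+\varphi\big)-\Tr\big(|\nabla\varphi|P_{[0,E]}|\nabla\varphi|\big)
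\le\Tr(E-H_{\Lambda_r})_+\le\Tr\big(1_{\Lambda_r}(E-H)_+1_{\Lambda_r}\big).
\]
The first inequality is the variational principle with trial operator $\varphi P_{[0,E]}\varphi$. The second follows by testing $(E-H)_+$ on the eigenfunctions of $H_{\Lambda_r}$. By stationarity and \eqref{eq:trace}, we obtain $\int_0^E\bar n_r\to\int_0^EN$ for every $E>0$. Since the integrands are nondecreasing, the convergence follows.

Next we compare $N$ with $\bar n_r$ for fixed $r$. Dirichlet bracketing gives $\bar n_r\le\bar n_{kr}$ for all integers $k\ge1$. For a bound in the opposite direction, let $1\le\ell\le r/2$. Choose a partition of unity $\sum_{j\in\Z^2}\varphi_j^2=1$, with $\varphi_j$ supported in $\Lambda_r(2(r-\ell)j)$ and $\sum_j|\nabla\varphi_j|^2\le C_1\ell^{-2}$. We have
\[
\sum_jq(\varphi_ju)\le q(u)+C_1\ell^{-2}\|u\|^2 .
\]
By the min-max principle, $\cN(E,\Lambda_R)$ is at most the sum of $\cN(E+C_1\ell^{-2},\Lambda_r(2(r-\ell)j))$ over the squares which meet $\Lambda_R$. Letting $k,R\to\infty$, we find at the continuity points of $N$ that
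\[
\bar n_r(E)\le N(E)\le\frac{r^2}{(r-\ell)^2}\,\bar n_r(E+C_1\ell^{-2}).
\]
Let $E<E'$ be continuity points in a fixed bounded set, with $\eta=E'-E\le1$. By \eqref{eq:count},
\[
N(E')-N(E)\le\bar n_r(E'+C_1\ell^{-2})-\bar n_r(E)+C\ell/r .
\]
We average over $r\in[L,2L]$ and use \eqref{eq:wegner} with $s=L$. The result is
\[
N(E')-N(E)\le C(\eta+\ell^{-2})(1+L\sqrt\rho)+C\ell/L .
\]
The choice $\ell=\eta^{-1/2}$, $L=2\eta^{-3/4}$ gives the bound $C\eta^{1/4}$, with $C$ depending on $\rho$ and on the bounded set. The continuity points are dense and $N$ is monotone, so the bound holds at all points.
\end{proof}

\section{Multiscale analysis}\label{s:msa}

In this section we fix $\bar E\ge1$ and a compact set $I\subset[-\bar E,\bar E]$, and we put $\zeta=1/20$. We define
\[
p(L,m)=\sup_{\substack{x,y\in\Z^2\\|x-y|\ge2L}}\PP\big(\text{for some $E\in I$, both $\Lambda_L(x)$ and $\Lambda_L(y)$ are $(E,m)$-singular}\big).
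\]
Here $\PP$ denotes outer probability, so the measurability of these events plays no role. Outer probability is subadditive. By Fubini's theorem, it is also submultiplicative on events determined by the poles in pairwise disjoint sets. Given $L_0$, we write $L_k=L_0^{2^k}$.

\begin{proposition}\label{p:msa}
There exists $L_*$, depending only on $\bar E$, with the following property. If
\[
L_0\ge L_*,\qquad\log\rho\le L_0^{1/3},\qquad L_0^{-1/3}\le m_0\le1,\qquad p(L_0,m_0)\le e^{-L_0^\zeta},
\]
then $p(L_k,m_0/2)\le e^{-L_k^\zeta}$ for all $k\ge0$.
\end{proposition}

\begin{proof}
Let $\ell\ge L_0$, $L=\ell^2$ and $m_0/2\le m\le1$. We claim that, if $L_*$ is large,
\begin{equation}\label{eq:step}
p(\ell,m)\le e^{-\ell^\zeta}\quad\Longrightarrow\quad p(L,m-15\ell^{-1/2})\le e^{-L^\zeta}.
\end{equation}
The proposition follows by induction, since $15\sum_kL_k^{-1/2}\le30L_0^{-1/2}\le m_0/2$. To prove \eqref{eq:step}, set
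\[
\eta=e^{-\sqrt\ell},\qquad s=\ell+4,\qquad M=\lfloor L/s\rfloor-1\ge\ell-6,\qquad n=\lceil\sqrt\ell\,\rceil .
\]

\textbf{Step 1.} Let $x\in\Z^2$, $E\in I$, and $r_j\in[js,js+1]$ for $1\le j\le M+1$. Assume that
\begin{enumerate}[\rm(A)]
\item $\dist(E,\sigma(H_{\Lambda_{r_j}(x)}))\ge\eta$ for all $j\le M$;
\item $\Lambda_L(x)$ does not contain $2n$ pairwise disjoint $(E,m)$-singular squares $\Lambda_\ell(z)$.
\end{enumerate}
We show that $\Lambda_L(x)$ is $(E,m-15\ell^{-1/2})$-regular.

Call $j\le M$ clean if $\Lambda_\ell(z)$ is $(E,m)$-regular whenever $r_j-3\le|z-x|\le r_j+1$. All these squares lie in $\Lambda_{r_{j+1}-2}(x)\subset\Lambda_L(x)$. Choose a maximal disjoint family of singular squares in $\Lambda_L(x)$. By (B) it has fewer than $2n$ members, and the center of every singular square in $\Lambda_L(x)$ is within distance $2\ell$ of the center of one of them. Hence at most $12n$ indices are not clean, and at least $\ell-13\sqrt\ell$ are clean.

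For a local solution $\psi$ in $\Lambda_L(x)$, let $F_j=\|\psi\|_{\Lambda_{r_j-2}(x)}$. This sequence is nondecreasing. If $j$ is clean, we apply \eqref{eq:apriori} and cover $\Lambda_{r_j}(x)\setminus\Lambda_{r_j-2}(x)$ by at most $CL$ unit squares. We obtain
\[
F_j\le CKL\,\eta^{-1}e^{-m\ell}F_{j+1}\le e^{-m\ell+2\sqrt\ell}F_{j+1}.
\]
Since $2\sqrt\ell\le m\ell\le\ell$, it follows that
\[
\|\chi_x\psi\|\le F_1\le e^{-(\ell-13\sqrt\ell)(m\ell-2\sqrt\ell)}F_{M+1}
\le e^{-(m-15\ell^{-1/2})L}\|\psi\|_{\Lambda_L(x)} .
\]

\textbf{Step 2.} Let $|x-y|\ge2L$. We choose the concentric squares so that (A) is unlikely to fail at both points for the same energy. Around $x$ we take $r_i=is$.

If (A) fails at $x$ and at $y$ for some $E\in I$, then for some $i,j$ an eigenvalue $\lambda\le\bar E+1$ of $H_{\Lambda_{r_i}(x)}$ is within $2\eta$ of the spectrum of $H_{\Lambda_{r'_j}(y)}$. Here $r'_j$ are the radii used around $y$. By \eqref{eq:count}, there are at most $CML^2$ such eigenvalues $\lambda$ in total, and they are independent of the poles in $\Lambda_L(y)$. We condition on them and average over $r_j'\in[js,js+1]$, using \eqref{eq:wegner} on a window of length $1$. This shows that there are deterministic radii $r'_j$ for which the probability of the event is at most
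\[
CM^2L^5(1+\sqrt\rho)\,\eta\le\tfrac12e^{-L^\zeta}.
\]
In the last inequality we used $\log\rho\le\ell^{1/3}$ and $L^\zeta=\ell^{1/10}$.

\textbf{Step 3.} If (B) fails at $x$ for some $E\in I$, we group the $2n$ disjoint singular squares into $n$ pairs. By independence, the probability of this event is at most
\[
(CL^2)^{2n}p(\ell,m)^n\le\big(C\ell^8e^{-\ell^\zeta}\big)^n\le e^{-n}\le\tfrac14e^{-L^\zeta}.
\]
The same holds at $y$. Outside the events of Steps 2 and 3, for every $E\in I$ both (A) and (B) hold at one of the points $x,y$. Step 1 then yields \eqref{eq:step}.
\end{proof}

\begin{proposition}\label{p:loc}
Let $L_0\ge2$ and $m>0$, and assume that $p(L_k,m)\le e^{-L_k^\zeta}$ for all $k\ge0$. Then $H$ is localized in the interior $J$ of $I$. The constant in Definition \ref{d:loc}(b) depends only on $\bar E$, $L_0$ and $m$.
\end{proposition}

\begin{proof}
Let $2L_k\le|x-y|<2L_{k+1}$. Suppose that, for every $E\in I$, one of the squares $\Lambda_{L_k}(x)$, $\Lambda_{L_k}(y)$ is $(E,m)$-regular. Take $R$ so large that $\Lambda_R$ contains both squares, and let $\psi_i$ be an orthonormal family of all the eigenfunctions of $H_{\Lambda_R}$ with eigenvalues in $I$. For $f\in C_c(J)$ with $|f|\le1$, the Cauchy--Schwarz inequality and \eqref{eq:trace} give
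\begin{align*}
\|\chi_xf(H_{\Lambda_R})\chi_y\|&\le\sum_i\|\chi_x\psi_i\|\,\|\chi_y\psi_i\|\\
&\le e^{-mL_k}\sum_i\|\psi_i\|_{\Lambda_{L_k}(x)}\|\psi_i\|_{\Lambda_{L_k}(y)}\le4\bar EL_k^2e^{-mL_k}.
\end{align*}
The spaces $\cH(\Lambda_R)$ increase with $R$, and their union is a form core for $H$. Hence $f(H_{\Lambda_R})\to f(H)$ strongly, and the bound passes to $H$. Since $J$ is open, the supremum defining $\cQ_J$ can be restricted to a countable subset of $C_c(J)$. Therefore $\cQ_J$ is measurable and
\[
\E\,\cQ_J(x,y)\le4\bar EL_k^2e^{-mL_k}+e^{-L_k^\zeta}.
\]
As $L_k>(|x-y|/2)^{1/2}$ and $\cQ_J\le1$, this proves (b).

By (b), almost surely $\sum_y\cQ_J(y,x)<\infty$ for all $x$. Thus
\[
\lim_{R\to\infty}\sup_t\big\|1_{\R^2\setminus\Lambda_R}e^{-itH}P_J\chi_x\big\|=0 .
\]
The operators $1_{\Lambda_R}P_J$ are compact by \eqref{eq:trace}. By the RAGE theorem, the range of $P_J\chi_x$ lies in the pure point subspace. Hence the spectrum in $J$ is pure point.

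It remains to prove exponential decay. By the Borel--Cantelli lemma, almost surely the following holds for every $x$ and all large $k$: if $2L_k\le|z-x|\le12L_{k+1}$ and $E\in I$, then $\Lambda_{L_k}(x)$ or $\Lambda_{L_k}(z)$ is $(E,m)$-regular.

Let $\psi$ be a normalized eigenfunction with eigenvalue $E\in J$, and choose $x$ with $\chi_x\psi\ne0$. Then $\Lambda_{L_k}(x)$ is $(E,m)$-singular for all large $k$. Given $y$ with $d=|y-x|$ large, take $k$ such that $8L_k\le d<8L_{k+1}$. All the squares $\Lambda_{L_k}(z)\subset\Lambda_{d/2}(y)$ are then $(E,m)$-regular, and Lemma \ref{l:iter} gives $\|\chi_y\psi\|\le e^{-md/8}$.
\end{proof}

\section{The bottom of the spectrum: proof of Theorem \ref{t:bottom}}\label{s:bottom}

Choose $\beta>0$ such that $\nu([\beta,1-\beta])>0$. We call the unit square centered at $z\in\Z^2$ marked if it contains exactly one pole $a$, this pole lies in $\Lambda_{1/4}(z)$, and $\alpha_a\in[\beta,1-\beta]$. Different unit squares are marked independently, with the same probability $\theta>0$. In a marked square, \eqref{eq:hardy} applied to the disk $D$ of center $a$ and radius $1/4$ gives
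\begin{equation}\label{eq:marked}
\int_D|u|^2\,dx\le\frac1{16\beta^2}\int_D|(i\nabla+A)u|^2\,dx .
\end{equation}

For large $L_0$, put $b=\lfloor L_0^{1/32}\rfloor$ and tile the plane with blocks of $b\times b$ unit squares. Every block meeting $\Lambda_{L_0}(x)$ contains a marked square, except on an event of probability at most
\[
CL_0^2(1-\theta)^{b^2}\le e^{-L_0^\zeta}.
\]
Outside this event, we apply \eqref{eq:poincare} to $|u|$ in each block, and then use \eqref{eq:dia} and \eqref{eq:marked}. Summing over the blocks, we obtain $\|u\|^2\le Cb^4q(u)$ for all $u\in\cH(\Lambda_{L_0}(x))$. Hence, for some $c\in(0,1]$ depending only on $\beta$,
\[
\inf\sigma(H_{\Lambda_r(x)})\ge2E_0\quad\text{for all }r\le L_0,\qquad\text{where }E_0=cL_0^{-1/8}.
\]

Let $I=[-1,E_0]$ and $\bar E=1$. By Lemma \ref{l:apriori}(ii), the square $\Lambda_{L_0}(x)$ is $(E,m_0)$-regular for all $E\in I$, with
\[
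m_0=\frac{c^2}{16K^2}\,L_0^{-1/4}.
\]
Thus $p(L_0,m_0)\le e^{-L_0^\zeta}$. If $L_0$ is large enough, all the assumptions of Proposition \ref{p:msa} hold, and Proposition \ref{p:loc} completes the proof.\qed

\section{Small circulations: the limit operator}\label{s:landau}

From now on $\nu=\delta_\alpha$ and $\rho=1/(2\pi\alpha)$. We set
\[
h_0(z)=\E\,h_\omega(z)=\frac1{2\pi}\int_{\R^2}G(z,a)\,da,\qquad k_\omega=h_\omega-h_0 .
\]
The function $h_0$ does not depend on $\alpha$ and satisfies $\Delta h_0=1$. With $\partial=\frac12(\partial_1-i\partial_2)$, we define
\[
\cD_\omega u=2e^{h_\omega}\partial(e^{-h_\omega}u),\qquad\cD_0u=2e^{h_0}\partial(e^{-h_0}u).
\]
For a smooth real function $h$ and a test function $u$, an integration by parts gives
\[
\int\big|2e^h\partial(e^{-h}u)\big|^2\,dx=\int\big|\big(i\nabla+(-\partial_2h,\partial_1h)\big)u\big|^2\,dx+\int(\Delta h)|u|^2\,dx .
\]
Since $h_\omega$ is harmonic away from the poles, $q(u)=\|\cD_\omega u\|^2$ for all $u\in\cH(\Omega)$. On the other hand, $H_0=\cD_0^*\cD_0$ is the Landau Hamiltonian with unit field, plus $1$. It is essentially self-adjoint on $C_c^\infty(\R^2)$, and $\sigma(H_0)=\{2,4,6,\dots\}$.

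We measure the distance between the two operators by
\[
d_R(\omega)=\int_{\Lambda_R}\big((e^{k_\omega}-1)^8+(e^{-k_\omega}-1)^8\big)\,dx .
\]

\begin{lemma}\label{l:dR}
For $\alpha\le1/8$ and every $R>0$ we have $\E\,d_R\le C_R\,\alpha$.
\end{lemma}

\begin{proof}
For $|s|\le8$, the exponential formula for Poisson processes gives
\[
\log\E\,e^{sk_\omega(z)}=\rho\int\big(e^{s\alpha G}-1-s\alpha G\big)\,da,\qquad G=G(z,a).
\]
The right hand side lies between $0$ and $64\rho\alpha^2\int G^2e^{|G|}\,da$. The last integral is bounded locally uniformly in $z$, so that $\E\,e^{sk_\omega(z)}=1+O(\alpha)$. It remains to expand the eighth powers, in which the constant terms cancel.
\end{proof}

The next two lemmas are deterministic. In them, $\omega_j$ is a sequence of configurations with positive circulations, and the index $j\ge1$ marks the corresponding objects.

\begin{lemma}\label{l:gamma}
Let $\Lambda$ be a square or the whole plane, and assume that $e^{\pm k_j}\to1$ in $L^8_{\rm loc}(\Lambda)$.
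\begin{enumerate}[\rm(i)]
\item If $v\in C_c^\infty(\Lambda)$, then $v_j=e^{k_j}v$ belongs to $\cH_j(\Lambda)$. Moreover, $v_j\to v$ and $\cD_jv_j\to\cD_0v$ in $L^2$.
\item If $u_j\in\cH_j(\Lambda)$ and $\|u_j\|^2+q_j(u_j)$ is bounded, then there is $u\in L^2(\Lambda)$ such that, along a subsequence, $u_j\to u$ in $L^2_{\rm loc}(\Lambda)$ and $\cD_ju_j\rightharpoonup\cD_0u$ weakly in $L^2(\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Near a pole $a$, the function $v_j$ is $|z-a|^{\alpha_a}$ times a smooth function. Removing a disk of radius $\varepsilon$ by a cut-off therefore changes it by $O(\varepsilon^{\alpha_a})$ in the form norm. This shows that $v_j\in\cH_j(\Lambda)$. The convergences follow from $\cD_jv_j=e^{k_j}\cD_0v$.

(ii) Let $w_j=e^{-k_j}u_j$. The identity
\[
\cD_0w_j=e^{-k_j}\cD_ju_j
\]
holds in the sense of distributions in the whole of $\Lambda$. Indeed, it holds when $u_j\in C_c^\infty(\Lambda\setminus\omega_j)$, and it extends by density because $e^{-k_j}\in L^2_{\rm loc}$.

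By H\"older's inequality, $w_j$ and $\partial w_j$ are bounded in $L^{8/5}_{\rm loc}$. By the interior elliptic estimate for $\partial$, the sequence $w_j$ is bounded in $W^{1,8/5}_{\rm loc}$. Hence a subsequence converges in $L^{8/3}_{\rm loc}$ to some $u$, and then $u_j=e^{k_j}w_j\to u$ in $L^2_{\rm loc}$. Passing to the limit in the displayed identity, we see that every weak limit of $\cD_ju_j$ equals $\cD_0u$.
\end{proof}

\begin{lemma}\label{l:proj}
Assume that $d_R(\omega_j)\to0$ for all $R$. Let $\Pi_j$ and $\Pi_0$ be the spectral projections of $H_j$ and $H_0$ on $[2n-1,2n+1]$, with $n\ge1$. Then $\|\chi_x(\Pi_j-\Pi_0)\|\to0$ for every $x\in\Z^2$.
\end{lemma}

\begin{proof}
Let $f\in L^2(\R^2)$ and $u_j=(H_j-i)^{-1}f$. Lemma \ref{l:gamma}(ii) applies to $u_j$. Testing the equation with the functions $v_j$ of Lemma \ref{l:gamma}(i), we see that every limit $u$ solves $(H_0-i)u=f$ in the sense of distributions. Hence $u=(H_0-i)^{-1}f$, and $u_j\rightharpoonup u$ weakly in $L^2$. Moreover,
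\[
\|u_j\|^2=|\operatorname{Im}\langle f,u_j\rangle|\to|\operatorname{Im}\langle f,u\rangle|=\|u\|^2 .
\]
So $H_j\to H_0$ in the strong resolvent sense. As $2n\pm1\notin\sigma(H_0)$, it follows that $\Pi_j\to\Pi_0$ strongly.

Now let $f_j\rightharpoonup f$ weakly in $L^2$. Then $\Pi_jf_j\rightharpoonup\Pi_0f$, and $q_j(\Pi_jf_j)$ is bounded. By Lemma \ref{l:gamma}(ii), $\chi_x\Pi_jf_j\to\chi_x\Pi_0f$ strongly. Also $\chi_x\Pi_0f_j\to\chi_x\Pi_0f$, because $\chi_x\Pi_0$ is compact. The same argument applies along any subsequence, and this proves convergence in norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:small}(i)]
Let $\bar E=2n_0+2$, and let $I$ be the closure of $J_\delta$. Put $m=\delta^2/(32K^2)$, with $K$ as in Lemma \ref{l:apriori}. The proof of that lemma also applies to $H_0$, with $\sigma(H_0)$ in place of the spectrum of the square. Consequently, if $\ell\ge6$, $E\in I$ and $H_0\psi=E\psi$ in $\Lambda_\ell$, then
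\begin{equation}\label{eq:landaudecay}
\|\chi_0\psi\|\le e^{-2m\ell}\|\psi\|_{\Lambda_\ell}.
\end{equation}
We fix $\ell\ge6$ so large that $e^{m\ell/2}\ge2\ell+3$, and that $L_0=\ell^2$ satisfies $L_0\ge L_*$ and $L_0^{-1/3}\le m/4$. These choices do not depend on $\alpha$.

\textbf{Step 1.} We claim that there is $\tau>0$ such that, whenever $d_\ell(\omega)\le\tau$, the square $\Lambda_\ell$ is $(E,m)$-regular for all $E\in I$.

Otherwise there are configurations with $d_\ell(\omega_j)\to0$, energies $E_j\to E\in I$, and local solutions $\psi_j$ at these energies with $\|\psi_j\|_{\Lambda_\ell}=1$ and $\|\chi_0\psi_j\|>e^{-m\ell}$. By \eqref{eq:cacc}, Lemma \ref{l:gamma}(ii) applies to $\varphi\psi_j$ for each $\varphi\in C_c^\infty(\Lambda_\ell)$. Thus a subsequence converges in $L^2_{\rm loc}(\Lambda_\ell)$ to some $\psi$ with $\|\psi\|_{\Lambda_\ell}\le1$ and $\|\chi_0\psi\|\ge e^{-m\ell}$.

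Let $v\in C_c^\infty(\Lambda_\ell)$, and take $\varphi=1$ near its support. With $v_j$ as in Lemma \ref{l:gamma}(i), we have
\[
\langle\cD_j(\varphi\psi_j),\cD_jv_j\rangle=E_j\langle\psi_j,v_j\rangle .
\]
Passing to the limit gives $H_0\psi=E\psi$ in $\Lambda_\ell$. This contradicts \eqref{eq:landaudecay} and proves the claim.

\textbf{Step 2.} By Step 1, Lemma \ref{l:dR} and stationarity, a given square $\Lambda_\ell(z)$ is $(E,m)$-singular for some $E\in I$ with probability at most $C\alpha$. Lemma \ref{l:iter} then gives
\[
p(L_k,m/4)\le CL_k^2\,\alpha\qquad\text{for all }k\ge0 .
\]
Let $k_0$ be the first index such that $L_{k_0}^{1/3}\ge\log\rho$. For small $\alpha$ we have $k_0\ge1$, and hence $L_{k_0}\le(\log\rho)^6$. Therefore, if $\alpha$ is small and $k\le k_0$,
\[
p(L_k,m/4)\le\frac{C(\log\rho)^{12}}{\rho}\le\exp\big(-(\log\rho)^{6\zeta}\big)\le e^{-L_k^\zeta}.
\]
We now apply Proposition \ref{p:msa}, starting from the scale $L_{k_0}$. It follows that $p(L_k,m/8)\le e^{-L_k^\zeta}$ for all $k\ge0$, and Proposition \ref{p:loc} gives localization in $J_\delta$.
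\end{proof}

Since $L_0$ and $m$ do not depend on $\alpha$, the proof also shows that
\begin{equation}\label{eq:uniform}
\E\,\cQ_{J_\delta}(x,y)\le C\exp(-|x-y|^{1/60}),\qquad\text{with $C$ independent of $\alpha$ for small $\alpha$}.
\end{equation}

\section{Delocalization near the Landau levels}\label{s:deloc}

Let $U$ be the operator of multiplication by $z/|z|$. We use the following results of Avron, Seiler and Simon \cite{ASS}; see also \cite{BES}. If $P$ is an orthogonal projection with $\|[U,P]\|_3<\infty$, then $PUP$ is a Fredholm operator on the range of $P$, and
\begin{equation}\label{eq:index}
\Ind P:=\Tr(P-UPU^*)^3
\end{equation}
equals its Fredholm index, up to a universal sign. If $P$ is the projection on one Landau level, then $\Ind P=\pm1$.

We note three consequences. First, $|\Ind P|\le\|[U,P]\|_3^3$. Second, $\Ind$ is additive on mutually orthogonal projections $P,P'$ of this class, because $PUP'$ and $P'UP$ are compact. Third,
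\begin{equation}\label{eq:constant}
\text{if $J$ is bounded and $\E\|[U,P_J]\|_3^3<\infty$, then $\Ind P_J$ is almost surely constant.}
\end{equation}
Indeed, up to a change of gauge, a translation of $\omega$ replaces $U$ by a translate $U'$. The function $U'-U$ is bounded and tends to zero at infinity, so $(U'-U)P_J$ is compact by \eqref{eq:trace}. Hence the index is invariant under translations, and the Poisson process is ergodic.

The next estimate is of the type used in \cite{AG}.

\begin{lemma}\label{l:schatten}
For every random bounded operator $T$,
\[
\big(\E\|[U,T]\|_3^3\big)^{1/3}\le C\sum_{y\in\Z^2}\jp y\Big(\sum_{x\in\Z^2}\jp x^{-3}\,\E\|\chi_{x+y}T\chi_x\|_3^3\Big)^{1/3}.
\]
\end{lemma}

\begin{proof}
Write $[U,T]=\sum_yT_y$, where $T_y=\sum_x\chi_{x+y}[U,T]\chi_x$. The blocks of $T_y$ have mutually orthogonal initial spaces and mutually orthogonal ranges. Therefore
\[
\|T_y\|_3^3=\sum_x\|\chi_{x+y}[U,T]\chi_x\|_3^3 .
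\]
In each block we may replace $U$ by $U-c$, with $c=U(x)$ for $x\ne0$ and $c=1$ for $x=0$. On the unit squares centered at $x$ and at $x+y$ we have $|U-c|\le C\jp y/\jp x$. The triangle inequality in $y$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:small}(ii)]
Fix $n\le n_0$ and let $\Pi=P_{[2n-1,2n+1]}$.

\textbf{Step 1.} We claim that $\Ind\Pi=\Ind\Pi_0\neq0$ almost surely, provided that $\alpha$ is small.

Choose $f\in C_c^\infty(2n-1,2n+1)$ with $0\le f\le1$ and $f=1$ on $[2n-\frac12,2n+\frac12]$. Then $|1_{[2n-1,2n+1]}-f|\le1_{J_\delta}$. We estimate $\Pi-f(H)$ by \eqref{eq:uniform} and $f(H)$ by \eqref{eq:smooth}. Together with \eqref{eq:trace2} and the inequality $\|T\|_3^3\le\|T\|^2\|T\|_1$, this gives
\begin{equation}\label{eq:dominate}
\E\|\chi_{x+y}\Pi\chi_x\|_3^3\le C\jp y^{-12},
\end{equation}
with $C$ independent of $\alpha$. The same bound holds for $\Pi_0$, whose kernel has Gaussian decay. By Lemma \ref{l:schatten} and \eqref{eq:constant}, $\Ind\Pi$ is a deterministic integer.

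Suppose that $\Ind\Pi\ne\Ind\Pi_0$ along a sequence $\alpha_j\to0$. We may assume that $\sum_j\alpha_j<\infty$, and we realize the corresponding processes $\omega_j$ on one probability space. By Lemma \ref{l:dR}, almost surely $d_R(\omega_j)\to0$ for all $R$. By Lemma \ref{l:proj}, \eqref{eq:trace2} and bounded convergence,
\[
\E\|\chi_{x+y}(\Pi_j-\Pi_0)\chi_x\|_3^3\to0\qquad\text{for all }x,y .
\]
The bound \eqref{eq:dominate} allows us to use dominated convergence in Lemma \ref{l:schatten}, and we obtain $\E\|[U,\Pi_j-\Pi_0]\|_3^3\to0$. By \eqref{eq:index}, $\Ind\Pi_j\to\Ind\Pi_0$ in probability. This is a contradiction, since these numbers are integers.

\textbf{Step 2.} We now fix such an $\alpha$. Suppose that $M_g$ is bounded for some $g\in C_c^\infty(\R)$ equal to $1$ on $[E-2\varepsilon,E+2\varepsilon]$, with $0<\varepsilon\le1$. We claim that $\Ind P_J=0$ for all sufficiently short intervals $J\subset[E-\varepsilon,E+\varepsilon]$.

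For $0<s\le\varepsilon$, let $f_s$ be the convolution of $1_J$ with a standard mollifier supported in $[-s,s]$. Then $f_s=f_sg$, and $\|\widehat{f_s}\|_{L^1}\le C\log(2/s)$ uniformly in $J$. Writing $f_s(H)$ as an integral of the operators $e^{-itH}g(H)$ and using Minkowski's inequality, we get
\[
\E\|\chi_yf_s(H)\chi_0\|_2^2\le C\jp y^{-10}\log^2(2/s).
\]
The function $1_J-f_s$ is supported in two intervals of length $2s$. Hence Theorem \ref{t:wegner} gives
\[
\E\|(P_J-f_s(H))\chi_0\|_2^2\le Cs^{1/4},\qquad\E\|P_J\chi_0\|_2^2\le C|J|^{1/4}.
\]
We choose $s=\varepsilon\jp y^{-40}$. Since $\|T\|_3^3\le\|T\|_2^2$ when $\|T\|\le1$, stationarity yields
\[
\E\|\chi_{x+y}P_J\chi_x\|_3^3\le C\min\big\{\jp y^{-10}\log^2(1+\jp y),\ |J|^{1/4}\big\}.
\]
The series $\sum_y\jp y^{-7/3}\log^{2/3}(1+\jp y)$ converges. By Lemma \ref{l:schatten}, it follows that $\E\|[U,P_J]\|_3^3<1$ when $|J|$ is small enough. By \eqref{eq:constant}, $\Ind P_J$ is then a deterministic integer of modulus less than $1$. This proves the claim.

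\textbf{Step 3.} Suppose that every $E\in[2n-1,2n+1]$ admits a function $g$ as in Step 2. By compactness, we can divide $[2n-1,2n+1]$ into finitely many disjoint intervals to which Step 2 applies. By additivity we get $\Ind\Pi=0$, in contradiction with Step 1.

Hence there is $E_n\in[2n-1,2n+1]$ such that $M_g$ is unbounded for all $g$ equal to $1$ near $E_n$. By part (i) we have $E_n\notin J_\delta$, that is, $|E_n-2n|\le\delta$.
\end{proof}

\appendix
\section{Diamagnetic, Hardy and Poincar\'e inequalities}

Since $A$ is smooth on the open set $\Omega\setminus\omega$, the diamagnetic inequalities hold for every configuration (see e.g.\ \cite{HS}). For $u\in\cH(\Omega)$ and $f\in L^2(\Omega)$,
\begin{equation}\label{eq:dia}
\big|\nabla|u|\big|\le|(i\nabla+A)u|,\qquad|e^{-tH_\Omega}f|\le e^{t\Delta}|f|\quad\text{a.e.},
\end{equation}
where $\Delta$ is the Laplacian on $\R^2$. The second inequality gives $\|1_Se^{-tH_\Omega}\|_2^2\le|S|/(8\pi t)$. Taking $t=1/(2E)$ and using $1_{[0,E]}(\lambda)\le e^{1-\lambda/E}$, we obtain
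\begin{equation}\label{eq:trace}
\Tr\big(1_S\,1_{[0,E]}(H_\Omega)\,1_S\big)\le E\,|S|,\qquad E>0 .
\end{equation}
Consequently,
\begin{equation}\label{eq:trace2}
\|\chi_xf(H)\chi_y\|_1\le E\qquad\text{if }|f|\le1_{(-\infty,E]}.
\end{equation}

Inequality \eqref{eq:dia} also gives the Davies--Gaffney estimate
\[
|\langle e^{-tH}f_1,f_2\rangle|\le e^{-d^2/(4t)}\|f_1\|\|f_2\|,
\]
where $d$ is the distance between the supports of $f_1$ and $f_2$. By \cite{Sikora}, this estimate implies that $\cos(t\sqrt H)$ has propagation speed at most $1$. Expanding $f(s^2)$ in cosines, we deduce that, for $f\in C_c^\infty(\R)$ and every $k$,
\begin{equation}\label{eq:smooth}
\|\chi_xf(H)\chi_y\|\le C_{f,k}\,\jp{x-y}^{-k},
\end{equation}
uniformly in $\omega$.

If $D$ is a disk centered at a pole $a$ and containing no other pole, then the Hardy inequality of Laptev and Weidl \cite{LW} reads
\begin{equation}\label{eq:hardy}
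\int_D|(i\nabla+A)u|^2\,dx\ge\dist(\alpha_a,\Z)^2\int_D\frac{|u|^2}{|x-a|^2}\,dx,\qquad u\in\cH(\R^2).
\end{equation}
It follows from a change of gauge and a Fourier expansion on each circle centered at $a$.

Finally, if $S$ is a square of side $b\ge1$ containing a disk $D$ of radius $1/4$, then
\begin{equation}\label{eq:poincare}
\int_S|v|^2\,dx\le Cb^4\Big(\int_S|\nabla v|^2\,dx+\int_D|v|^2\,dx\Big),\qquad v\in H^1(S).
\end{equation}
Indeed, the mean $\bar v$ of $v$ over $S$ satisfies $\|v-\bar v\|_S\le(b/\pi)\|\nabla v\|_S$ and $|\bar v|\,|D|^{1/2}\le\|v\|_D+\|v-\bar v\|_S$.

\end{document}
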